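# The Lyapunov spectrum of the Anderson model on wide strips at weak disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lyapunov exponents of the Anderson model on a wide strip or bar are computed to leading order at weak disorder. On a strip, the coupling constant only has to be polynomially small in the width. One explicit formula covers the spectrum from the inverse localization length up to any fixed fraction, less than one, of the open channels. It holds for every bounded single-site distribution. The spectrum is not equidistant, which disproves the formula predicted from the random phase property. At the bottom of the spectrum one obtains the exact constant in the Thouless relation and the doubling of the localization length by a magnetic flux. The proof evaluates Birkhoff sums by means of an averaged Kolmogorov operator.

## 1. Main results and discussion

The results are stated first. Their relation to earlier work is discussed in the remarks that follow.

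Let $d\ge2$, $L=W^{d-1}$ and $\mathbb C^L=\ell^2(\mathbb Z_W^{d-1})$. On $\ell^2(\mathbb Z,\mathbb C^L)$ consider the Anderson Hamiltonian
$$(H\psi)_n=-\psi_{n+1}-\psi_{n-1}+A\psi_n+\lambda V_n\psi_n .$$
The matrices $V_n$ are diagonal. Their entries $V_n(x)$ are real, i.i.d., bounded, centered and of unit variance. The matrix $A$ is the nearest-neighbor hopping on the cross-section, with a magnetic flux $\varphi\in[0,\pi)^{d-1}$. Its eigenvectors are the plane waves $L^{-1/2}e^{2\pi\imath q\cdot x/W}$, with eigenvalues
$$\epsilon_q=-2\sum_{\mu=1}^{d-1}\cos\frac{2\pi q_\mu+\varphi_\mu}{W},\qquad q\in\mathbb Z_W^{d-1}.$$
Put $\beta=1$ if $\varphi=0$, and $\beta=2$ otherwise. The Lyapunov exponents $0\le\gamma_1\le\dots\le\gamma_L$ at energy $E$ are defined by
$$\sum_{j>L-p}\gamma_j=\lim_{n\to\infty}\frac1n\,\mathbf E\log\|\wedge^p(\mathcal T_n\cdots\mathcal T_1)\|,\qquad \mathcal T_n=\begin{pmatrix}A-E+\lambda V_n&-1\\1&0\end{pmatrix}.$$
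They are labeled from the bottom, so that $1/\gamma_1$ is the localization length.

A channel $q$ is *open* if $\epsilon_q-E=2\cos\vartheta_q$ for some $\vartheta_q\in(0,\pi)$. Its inverse velocity is then $a_q=(2\sin\vartheta_q)^{-1}\ge\frac12$. Let $N$ be the number of open channels and $P$ the projection on their span $\mathbb C^N$. Let $a=\operatorname{diag}(a_q)$, and write $\langle B\rangle=L^{-1}\operatorname{Tr}B$ for matrices on $\mathbb C^N$. Define an increasing function $g$ on $[0,N/L)$ by
$$g\big(\langle m_s\rangle\big)=\langle a^2m_s\rangle,\qquad m_s=\frac{s}{\sqrt{a^2+s^2}},\qquad s\ge0. \tag{1}$$

Resonances are measured by a number $\delta$. Let $\vartheta$ be the vector of the *distinct* wave numbers $\vartheta_q$. Then $\delta$ is the minimum of $1$, of $|(\epsilon_q-E)^2-4|^{1/2}$ over all $q$, and of $|e^{\imath l\cdot\vartheta}-1|$ over all integer vectors $l$ with $0<\|l\|_1\le4$.

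**Theorem 1.** *There are absolute constants $K,c>0$ with the following property. Let $M\ge2$. Suppose that $|V_n(x)|\le M$, that the eigenvalues of $A$ have multiplicity at most $M$, and that*
$$N\ge L/M,\qquad\langle a^{3/2}\rangle\le M .\tag{2}$$
*If $W\ge W_0(d,M)$ and $0<\lambda\le(\delta/L)^K$, then for all $1\le j\le(1-\frac1M)N$*
$$\gamma_j=\lambda^2\,g\Big(\frac{j-1+1/\beta}{L}\Big)\big(1+\mathcal O(W^{-c})\big).\tag{3}$$
*The constant in the error term depends only on $d$ and $M$. In particular,*
$$\frac1{\gamma_1}=\frac{\beta L}{\lambda^2}\,\frac{\langle a^{-1}\rangle}{\langle a\rangle}\,\big(1+\mathcal O(W^{-c})\big).\tag{4}$$

On a strip the hypotheses hold for most energies, and the sums over channels become integrals. Let $g_E$ be defined by (1) with $\langle\cdot\rangle$ replaced by
$$\langle f(a)\rangle_E=\int_{|E+2\cos\theta|<2}\frac{d\theta}{2\pi}\;f\Big(\big(4-(E+2\cos\theta)^2\big)^{-1/2}\Big).$$

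**Corollary 1.** *Let $d=2$. Fix $\varphi$, a number $\varrho_0<1$ and a compact set $I\subset(-4,4)\setminus\{0\}$. There are an absolute constant $K'$ and sets $\mathcal E_W$ of Lebesgue measure $\mathcal O(W^{-1/4})$ such that, as $W\to\infty$,*
$$\gamma_j=\lambda^2\,g_E\Big(\frac{j-1+1/\beta}{W}\Big)\,(1+o(1))$$
*uniformly in $E\in I\setminus\mathcal E_W$, $\;0<\lambda\le W^{-K'}$ and $1\le j\le\varrho_0N$.*

**Remark 1.** Differentiating (1) gives
$$g'(\langle m_s\rangle)=\frac{\langle a^4(a^2+s^2)^{-3/2}\rangle}{\langle a^2(a^2+s^2)^{-3/2}\rangle},\qquad g'(0)=\frac{\langle a\rangle}{\langle a^{-1}\rangle}.\tag{5}$$
This is a weighted mean of $a^2$. The logarithmic $s$-derivative of the weight is $-3s/(a^2+s^2)$, which increases with $a$. Hence $g_E$ is strictly convex, and the Lyapunov spectrum of a wide strip is not equidistant.

Römer and Schulz-Baldes [15] proposed that the Anderson strip has a *random phase property*. For $\beta=1$ they deduced from it the equidistant spectrum
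$$\gamma_j=\frac{\lambda^2}{L}\,\frac{(\sum_qa_q)^2}{N(N+1)}\,j+\mathcal O(\lambda^3).$$
By Corollary 1 this formula, and therefore the exact random phase property, fails on wide strips. It fails already for $j=1$: the true coefficient of $\lambda^2$ differs from the predicted one by the asymptotic factor $\langle1\rangle_E^2/(\langle a\rangle_E\langle a^{-1}\rangle_E)<1$.

**Remark 2.** The quotient $\langle a^{-1}\rangle/\langle a\rangle$ is the mean square of the longitudinal velocity on the Fermi surface. Thus (4) proves, for the lattice model in the stated regime, the law for thick wires predicted by Thouless [19], Dorokhov [6] and Efetov and Larkin [8], including the factor $\beta$. See [4] for a review. I have not found the profile (1) in the literature.

**Remark 3.** The closest rigorous work is that of Schulz-Baldes [18], see also [14]. At fixed width and nonresonant energy it gives $\gamma_1\ge\lambda^2/(8W)+\mathcal O(\lambda^3)$. It also expresses the coefficient of $\lambda^2$ through averaged channel weights, which are left undetermined. The remainder is not controlled in $W$.

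Sadel and Schulz-Baldes [16] computed the whole perturbative spectrum when $A=0$ and $V_n$ is a full Hermitian random matrix. All velocities are then equal, and the spectrum is equidistant. For GOE blocks at fixed coupling, Drogin [7] proved that all gaps are at least of the order of the inverse block size. An exact solution of a multichannel continuum model is given in [10].

For diagonal disorder, diffusion limits of the transfer matrices at fixed width were obtained in [1, 2, 17, 20]. In [2] the velocities are made equal by sending the transverse hopping to zero. Bourgain [5] gave a nonperturbative lower bound on $\gamma_1$, which decays faster than exponentially in $W$.

**Remark 4.** For $d\ge3$ the spectrum of $A$ is simple for almost every $\varphi$, because $\epsilon_q-\epsilon_{q'}$ is a nonzero analytic function of $\varphi$ when $q\ne q'$. If $\varphi=0$ and $W$ is prime, irreducibility of the cyclotomic polynomial bounds the multiplicities by $2^{d-1}(d-1)!$. The second condition in (2) fails only on a set of energies of measure $\mathcal O(1/M)$, by Chebyshev's inequality. By the Appendix, $\delta>0$ for almost every $E$.

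**Remark 5.** The exponents $K,K'$ are large and have not been optimized. Nothing is claimed about the limit $W\to\infty$ at fixed $\lambda$, about resonant energies, or about the exponents with $j/N\to1$.

**Remark 6.** The starting point is the idea of [16]. Expanding one step of the dynamics in $\lambda$ and averaging over the free rotation produces a second-order operator $\hat{\mathcal L}$, and the Birkhoff sums of $\hat{\mathcal L}F$ are small. In [16] this is combined with hypoellipticity, and in the application there the limiting measure is the Haar measure. Here the measure is never identified. Instead, explicit functions $F$ are constructed for which all estimates are uniform in the dimension.

Several other ingredients are borrowed. Closed channels are eliminated in the spirit of [17, 18]. Lemma 6 is a Doeblin argument. Identity (20) is modeled on the Hopf–Bronstein relation of radiative transfer [12]. The function $F^-$ of Section 4 is a regularized version of the capacity that appears in [3, 9, 11].

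Section 2 constructs $\hat{\mathcal L}$. The sums $\Gamma_k=\gamma_1+\dots+\gamma_k$ are computed in Section 3 for $k\le LW^{-1/100}$. Section 4 treats larger $k$ by a different argument and completes the proof of Theorem 1. Corollary 1 is proved in Section 5.

## 2. The averaged Kolmogorov operator and its properties

In Sections 2–4 the hypotheses of Theorem 1 are in force, and $1\le k\le(1-\frac1{2M})N$. Constants depend only on $d$ and $M$. The exponents in $W^{-c}$ and $(L/\delta)^C$ are absolute and may change from line to line.

Put $\alpha=\langle a\rangle$ and $\ell=a^{-1}\le2$. By (2), the numbers $\alpha$, $\langle\ell\rangle$ and $N/L$ are bounded above and away from zero. Hölder's inequality for traces gives
$$\langle aQ\rangle\le C\langle Q\rangle^{1/3}\quad\text{for }0\le Q\le1,\qquad\text{in particular}\quad\|a\|/L\le CW^{-1/3}.\tag{6}$$

### 2.1. Reduction to the open channels

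Let $\zeta$ be the function of $A$ with $\zeta+\zeta^{-1}=A-E$ that equals $e^{\imath\vartheta_q}$ on the open channels and has modulus less than one on the closed ones. Let $b$ be a function of $A$ with $\imath b^2=(\zeta^{-1}-\zeta)^{-1}$ and $b=a^{1/2}$ on the open channels. The definition of $\delta$ gives $\|b\|^2\le1/\delta$ and $\|\zeta P^\perp\|\le1-\delta/3$.

For a solution of $H\psi=E\psi$ define amplitudes $\phi^\pm_n$ by
$$\psi_n=b^*(\phi_n^++\phi_n^-),\qquad\psi_{n-1}=b^*\big(\zeta^*\phi_n^++(\zeta^*)^{-1}\phi_n^-\big).$$
With $U_n=bV_nb$, the Schrödinger equation becomes
$$\phi^\pm_{n+1}=(\zeta^*)^{\mp1}\big(\phi_n^\pm\mp\imath\lambda U_n^*(\phi_n^++\phi_n^-)\big).$$
The current $\operatorname{Im}\psi_{n-1}^*\psi_n$ is conserved. When $P^\perp\phi^+=0$, it equals $\frac12(|P\phi^+|^2-|P\phi^-|^2)$.

Consider two nested subspaces, of dimensions $L$ and $L-k$, on which the current vanishes. Write them as
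$$\{\phi^-=R^*\phi^+\}\supset\{\phi^-=R^*\phi^+,\ \hat v^*\phi^+=0\},$$
where $\hat v$ is an $L\times k$ matrix. They evolve according to
$$R_{n+1}=\zeta\big(\mathcal K_n^{-1}(1+R_n)-1\big)\zeta,\qquad\hat v_{n+1}=\zeta\mathcal K_n^{-1}\hat v_n,\qquad\mathcal K_n=1+\imath\lambda(1+R_n)U_n .\tag{7}$$
Set $r=PRP$, $v=P\hat v$ and $z=(r,v)$. The formula for the current shows that $r$ is unitary on $\mathbb C^N$. Let $\Pi$ be the orthogonal projection on the range of $v$, and put
$$e=\max\big\{\|P^\perp R\|,\ \|RP^\perp\|,\ \|P^\perp\hat v(v^*v)^{-1/2}\|\big\}.$$
Transposition and complex conjugation refer to the position basis.

**Lemma 1.** *There is a random initial condition, independent of the potential, such that $e_n\le C\lambda\delta^{-2}$ for all $n$ and*
$$\lim_{n\to\infty}\tfrac1n\,\mathbf E\log\det(v_n^*v_n)=-2\Gamma_k .$$
*If $\beta=1$, then in addition, at all times,*
$$r^{\mathsf T}=r,\qquad r^*\Pi r=\overline\Pi.\tag{8}$$

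*Proof.* Draw the pair of subspaces from the measure that is invariant under the unitary elements of the symplectic group. Use the real symplectic group and real subspaces if $\beta=1$, and the Hermitian symplectic group otherwise. Condition on the open set $\{e_0<\lambda\}$, and normalize $v_0^*v_0=1$. This set is nonempty, since it contains the pairs with $R=P$ and $\hat v=P\hat v$.

As long as $e_n\le1$, (7) gives $e_{n+1}\le(1-\delta/3)(e_n+C\lambda/\delta)$. This proves the first claim.

Let $\Omega$ be the unit $p$-vector of a uniformly distributed isotropic $p$-plane. The Cartan decomposition of a symplectic matrix $\mathcal T$ gives $\|\wedge^p\mathcal T\,\Omega\|\ge\|\wedge^p\mathcal T\|\,|\Omega_{\mathcal T}^*\Omega|$ for some isotropic unit $p$-vector $\Omega_{\mathcal T}$. The law of $\log|\Omega^*_{\mathcal T}\Omega|$ does not depend on $\mathcal T$. It is integrable, being the logarithm of the modulus of a nonzero analytic function on a compact connected group. Our initial law has a bounded density. Therefore the mean growth rates of volume on the two subspaces are $\sum_j\gamma_j$ and $\sum_{j>k}\gamma_j$.

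Since $R_n$ is bounded, volumes may be measured in the coordinate $\phi^+$. By (7), if $\phi_n^+=B\phi_0^+$, then $\hat v_n=(B^*)^{-1}\hat v_0$. For isometries $v,w$ with complementary orthogonal ranges, Jacobi's identity states that
$$\det(w^*B^*Bw)=|\det B|^2\,\det\big(v^*(B^*B)^{-1}v\big).\tag{9}$$
Together with $v_n^*v_n\le\hat v_n^*\hat v_n\le2v_n^*v_n$, this yields the limit.

If $\beta=1$, both subspaces are invariant under conjugation of $\psi$. This operation preserves the condition $P^\perp\phi^+=0$, and it acts on the open channels by $(\phi^+,\phi^-)\mapsto(\overline{\phi^-},\overline{\phi^+})$. Hence $r^*r^{\mathsf T}=1$, and $r\bar v$ has the same range as $v$. This is (8). ∎

Fix a weak limit point $\nu$ of the averaged laws $\frac1n\sum_{m<n}\operatorname{law}(r_m,\Pi_m)$. Thus $\nu(G)$ is a limit of averaged Birkhoff sums of $G$.

### 2.2. Birkhoff sums

Let $\mathbb T$ be the torus of phases $\theta=(\theta_q)$ on the open channels that depend on $q$ only through $\epsilon_q$. It acts by $\theta\cdot z=(e^{\imath\theta}re^{\imath\theta},e^{\imath\theta}v)$. For a site $x$ put $\xi_x=a^{1/2}P\mathbf 1_x$ and
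$$\xi=e^{-\imath\theta}\xi_x,\qquad\eta=e^{\imath\theta}\xi_x,\qquad\chi=\xi+r\eta,\qquad\omega=\xi^*\chi,\qquad c_t=\frac{\imath t}{1+\imath t\omega}.$$
Then $|\xi|^2=|\eta|^2=\alpha$, and
$$c_t=\imath t+\omega t^2+\mathcal O(t^3),\qquad c_t+\bar c_t=|c_t|^2|\chi|^2 .$$
Let $\mathbb E$ denote the uniform average over $x$ and $\theta\in\mathbb T$. Define a curve $z(t)$ and an operator $\hat{\mathcal L}$ by
$$r(t)=(1-c_t\chi\chi^*)r,\qquad v(t)=(1-c_t\chi\xi^*)v,\qquad\hat{\mathcal L}F(z)=\frac L2\,\mathbb E\,\partial_t^2F(z(t))\Big|_{t=0}.\tag{10}$$

A *test function* of degree $d_F\in\{0,1\}$ is a smooth $\mathbb T$-invariant function $F(r,v)$ with two properties:

- $F(r,vB)=F(r,v)+d_F\log\det(B^*B)$ for all $B\in\mathrm{GL}(k,\mathbb C)$.
- Its derivatives of orders one to three are bounded by $L^{C_0}$ at the points with $v^*v=1$.

Here $C_0$ is an absolute constant. All functions used below are built from matrices, inverse matrices and smoothing parameters that are bounded by fixed powers of $L$. Hence one value of $C_0$ serves for all of them.

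**Proposition 1.** *If $K$ is large enough, then every test function satisfies*
$$\nu(\hat{\mathcal L}F)=-2d_F\lambda^{-2}\Gamma_k+\mathcal O(L^{-2}).$$

*Proof.* The factors $\zeta$ in (7) act on $z$ as the element $\vartheta\in\mathbb T$, so they do not change $F$. Keep $(R_n,\hat v_n)$ fixed, with $v_n$ normalized, and expand $F(z_{n+1})$ to second order in $\lambda$. The linear term has mean zero. In the quadratic term replace $(R_n,\hat v_n)$ by $(r_n\oplus0,v_n)$. By Lemma 1 this costs at most $\lambda^3(L/\delta)^C$, as does the Taylor remainder.

For $R=r\oplus0$ the Schur complement formula gives $P\mathcal K^{-1}P=(1+\imath(1+r)S)^{-1}$, where
$$S=\lambda\sum_xV(x)\xi_x\xi_x^*-\imath\lambda^2PUP^\perp UP+\mathcal O(\lambda^3\delta^{-3}).$$
Functions of $A$ have a constant diagonal in the position basis. So the second term has mean $\lambda^2\varsigma a=\lambda^2\varsigma\sum_x\xi_x\xi_x^*$, where $\varsigma=-\imath L^{-1}\operatorname{Tr}(b^2P^\perp)$ is real. The choice $S=t\xi_x\xi_x^*$ produces the curve (10) with $\theta=0$. Hence the conditional mean of $F(z_{n+1})-F(z_n)$ is $\lambda^2\mathcal LF(z_n)+\mathcal O(\lambda^3(L/\delta)^C)$, with
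$$\mathcal LF(z)=\sum_x\big(\tfrac12\partial_t^2+\varsigma\partial_t\big)F(z(t))\Big|_{t=0,\ \theta=0}.$$
Summing over $n$ and using Lemma 1 gives
$$\nu(\mathcal LF)=-2d_F\lambda^{-2}\Gamma_k+\mathcal O(\lambda(L/\delta)^C).$$

Since $F$ is invariant, $\mathcal LF(\theta\cdot z)$ is given by the same expression with the phase $\theta$ in place of $0$. It is therefore a trigonometric polynomial $\sum_{\|l\|_1\le4}e^{\imath l\cdot\theta}G_l(z)$. The functions $G_l$ have Lipschitz constant at most $(L/\delta)^C$. One step of the process differs from the rotation by $\vartheta$ by at most $\lambda(L/\delta)^C$. Thus
$$|(1-e^{\imath l\cdot\vartheta})\,\nu(G_l)|\le\lambda(L/\delta)^C .$$
There are at most $(2L+1)^4$ frequencies, so all terms with $l\neq0$ are negligible.

It remains to identify $G_0$. The first-order part of $\mathcal L$ averages to a multiple of the vector field $(\dot r,\dot v)=-\imath(ar+ra,\,av)$. This field is tangent to the orbits of $\mathbb T$ and annihilates $F$. Hence $G_0=\hat{\mathcal L}F$. ∎

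From now on all quantities are evaluated at points with $v^*v=1$. Two symmetries will be used.

First, adding a constant $t$ to $\theta$ fixes $\xi\xi^*$ and $\eta\eta^*$ and multiplies $\eta\xi^*$ by $e^{2\imath t}$. So a monomial with unequal numbers of factors $\eta\xi^*$ and $\xi\eta^*$ has mean zero. We call this the *phase rule*.

Second, consider the involution $z\mapsto z'=(r^*,r^*v)$. With $\chi'=\eta+r^*\xi$ one computes
$$r(t)^*=(1-\bar c_t\chi'\chi'^*)r^*,\qquad r(t)^*v(t)=(1-\bar c_t\chi'\eta^*)r^*v .$$
This is the curve (10) through $z'$, with $(t,\theta)$ replaced by $(-t,-\theta)$. Hence the involution commutes with $\hat{\mathcal L}$. A prime will denote composition with the involution. Every estimate derived from Proposition 1 then also holds for the primed quantities.

### 2.3. Moments of the noise

Write $q\sim q'$ if $\epsilon_q=\epsilon_{q'}$. Let $\mathcal D$ be the indexed family of the following sets of open channels:

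- the equivalence classes of $\sim$;
- the sets $D_p=\{q:q+p\sim q\}$ for $p\ne0$;
- the sets $\tilde D_p=\{q:p-q\sim q\}$, where $p=0$ is omitted if $\beta=1$.

The family has at most $3L$ members, and each channel belongs to at most $2M+1$ of them.

Each member has at most $2L/W$ elements. To see this, fix all coordinates of $q$ but the $\mu$-th. The defining equation then prescribes the value of a sinusoid in $2\pi q_\mu/W$. In the three cases its amplitude is $2$, $4\sin(\pi p_\mu/W)$ and $4\sin((\pi p_\mu+\varphi_\mu)/W)$. For a suitable $\mu$ the amplitude is nonzero, and there are at most two solutions.

Put $\Xi=\binom\xi\eta\in\mathbb C^{2N}$, and let $a$ act on both components. The norms $\|\cdot\|_{L^p}$ refer to $\mathbb E$.

**Lemma 2.** *For all matrices $B$ of suitable size,*
$$\big\|\Xi^*B\Xi-L^{-1}\operatorname{Tr}(aB)\big\|_{L^2}\le CW^{-1/6}\|B\|,\tag{11}$$
$$\|B\Xi\|_{L^4}^2\le CL^{-1}\operatorname{Tr}(BaB^*).\tag{12}$$

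*Proof.* For an $N\times N$ matrix $B$ one has
$$\xi^*B\xi=\frac1L\sum_{q,q'}\sqrt{a_qa_{q'}}\,B_{qq'}\,e^{\imath(\theta_q-\theta_{q'})+2\pi\imath(q-q')\cdot x/W}=\langle aB\rangle+S_1(B)+S_2(B).$$
Here $S_1$ collects the terms with $q\sim q'$ and $q\ne q'$, and $S_2$ those with $q\not\sim q'$. Averaging over $x$ gives
$$\mathbb E|S_1(B)|^2=\frac1{L^2}\sum_{p\ne0}\Big|\sum_{q\in D_p}a_qB_{q,q+p}\Big|^2\le\alpha\|B\|^2\max_{p\neq0}\langle a1_{D_p}\rangle .\tag{13}$$
In $S_2$ at most $M^2$ terms share a frequency in $\theta$. Hence
$$\mathbb E|S_2(B)|^2\le M^2L^{-2}\operatorname{Tr}(aBaB^*)\le M^2\alpha\|B\|^2\|a\|/L .$$
The form $\eta^*B\eta$ has the same law as $\xi^*B\xi$. The form $\xi^*B\eta$ is estimated like $S_2$, with $2M^2$ in place of $M^2$. Now (11) follows from (6).

For (12), the triangle inequality reduces the claim to a scalar $B\xi$, with $B$ a single row. At fixed $x$ this is a sum $\sum_Df_De^{-\imath\theta_D}$ over the equivalence classes, with independent uniform phases. Its fourth moment is at most $2(\sum_D|f_D|^2)^2$, and $\sum_D|f_D|^2\le ML^{-1}BaB^*$. ∎

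Write $\operatorname{tr}=k^{-1}\operatorname{Tr}$ for $k\times k$ matrices. Put
$$y=v^*\xi,\qquad y'=v^*r\eta,\qquad X=\operatorname{tr}(v^*av),\qquad X_D=\operatorname{tr}(v^*a1_Dv).$$

**Lemma 3.** *On the support of $\nu$,*
$$\frac{L^2}{k^2}\,\mathbb E|y|^2|y'|^2=XX'+\frac{2-\beta}{k}\operatorname{tr}\big((v^*av)^2\big)+\mathcal O\Big(\sum_{D\in\mathcal D}(X_D^2+X_D'^2)\Big).$$

*Proof.* Decompose $|y|^2=\xi^*\Pi\xi$ and $|y'|^2=\eta^*\Pi'\eta$ as in the previous proof. Parts of different types are orthogonal. The constant parts give the term $XX'$.

Since $|\Pi_{qq'}|^2\le\Pi_{qq}\Pi_{q'q'}$, the identity in (13) gives $\mathbb E|S_1(\Pi)|^2\le k^2L^{-2}\sum_{p\ne0}X_{D_p}X_{D_{-p}}$. The same holds for $\Pi'$. So the product of the parts $S_1$ belongs to the error term.

The mean of the product of the parts $S_2$ is
$$\frac1{L^2}\sum_p\ \sum_{q,q'\in\tilde D_p,\ q\not\sim q'}a_qa_{q'}\,\Pi_{qq'}\,\Pi'_{p-q,\,p-q'}.$$
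By the Cauchy–Schwarz inequality the inner sum is bounded by $k^2X_{\tilde D_p}X'_{\tilde D_p}$. This settles all terms except $p=0$ for $\beta=1$. In that case (8) gives $\Pi'_{-q,-q'}=\overline{\Pi_{qq'}}$. The inner sum is then $\operatorname{Tr}(a\Pi a\Pi)$ minus the terms with $q\sim q'$. The latter are bounded by $k^2\sum_DX_D^2$, where $D$ runs over the equivalence classes. ∎

## 3. Control of Birkhoff sums in the case $k\le LW^{-1/100}$

**Proposition 2.** *For $k\le LW^{-1/100}$,*
$$\Gamma_k=\frac{\lambda^2}{2L}\,\frac{\alpha}{\langle\ell\rangle}\,k(k+2-\beta)\,\big(1+\mathcal O(W^{-c})\big).$$

Set $\varepsilon=W^{-1/600}$ and $h=a+rar^*$. For $f\ge0$ diagonal in the plane wave basis, define
$$G_f=(v^*v)^{-1/2}v^*fv\,(v^*v)^{-1/2},\qquad X_f=\operatorname{tr}G_f,\qquad Y_f=\frac{\langle f(\ell+r\ell r^*)\rangle}{2\langle\ell\rangle}.$$
Note that $G_1=1$, $Y_1=1$, $0\le Y_f\le C\langle f\rangle$ and $X=X_a\ge\frac12$. A dot denotes $\partial_t$ at $t=0$ along the curve (10), and $\hat{\mathcal L}$ acts entrywise on matrices.

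The main point is that $G_f$ and $Y_f$ approximately satisfy the same linear equation. This will force them to agree, and the moment of $Y_a$ that is needed can be computed.

**Lemma 4.** *One has*
$$\operatorname{tr}\big|\hat{\mathcal L}G_f-\langle fh\rangle G_a+2\alpha G_{af}\big|\le C\varepsilon\|f\|X,\tag{14}$$
$$\big|\hat{\mathcal L}Y_f-\langle fh\rangle Y_a+2\alpha Y_{af}\big|\le C\varepsilon\|f\|,\tag{15}$$
$$L\,\mathbb E\operatorname{tr}\dot G_f^2\le C\varepsilon^2\|f\|^2X,\qquad L\,\mathbb E\dot X_f^2\le C\varepsilon^2\|f\|X_fX,\qquad|\dot Y_f|\le C\|f\|/L.\tag{16}$$

*Proof.* Put $y_f=v^*f\chi$. From (10),
$$v(t)^*fv(t)=G_f-c_ty_fy^*-\bar c_tyy_f^*+|c_t|^2(\chi^*f\chi)\,yy^*.$$
For $f=1$ the relation $c_t+\bar c_t=|c_t|^2|\chi|^2$ reduces this to
$$v(t)^*v(t)=1-c_ty'y^*-\bar c_tyy'^*.\tag{17}$$
Hence $(v(t)^*v(t))^{-1/2}=1+tN_1+t^2(N_2+\frac32N_1^2)+\mathcal O(t^3)$, where
$$N_1=\tfrac\imath2(y'y^*-yy'^*),\qquad N_2=\tfrac12(\omega y'y^*+\bar\omega yy'^*).$$
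The phase rule gives $\mathbb EN_2=0$. The matrices $\Pi'$ and $f\Pi f$ have rank at most $k$, so (12) and (6) give
$$\|y\|_{L^4}^2\le CkX/L,\qquad\|y'\|_{L^4}\le C\varepsilon,\qquad\|y_f\|_{L^4}\le C\varepsilon\|f\|.\tag{18}$$

The coefficient of $t^2$ in $G_f(z(t))$ is
$$(\chi^*f\chi)yy^*-\omega y_fy^*-\bar\omega yy_f^*+N_2G_f+G_fN_2,$$
up to a matrix of trace norm at most $C|y|^2(|y'||y_f|+\|f\||y'|^2)$. By (18), this remainder contributes at most $C\varepsilon^2\|f\|X$ to (14). The phase rule gives $L\,\mathbb E\,\omega y_fy^*=\alpha G_{af}$. In the first term, (11) and (18) allow us to replace $\chi^*f\chi$ by its mean $\langle fh\rangle$, at a cost $C\varepsilon\|f\|X$. Since $L\,\mathbb Eyy^*=G_a$, this proves (14).

Next, $\dot G_f=-\imath y_fy^*+\imath yy_f^*+N_1G_f+G_fN_1$. With (18) this gives the first bound in (16). It also gives $k|\dot X_f|\le2|y|(|y_f|+|G_fy'|)$. By (12),
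$$\|y_f\|_{L^4}^2+\|G_fy'\|^2_{L^4}\le CL^{-1}\|a\|\,\|f\|\,kX_f ,$$
and the second bound follows from (6).

Finally let $B=r\ell r^*$. Along the curve, $\operatorname{Tr}(fB)$ changes by
$$-2\operatorname{Re}(c_t\,\chi^*Bf\chi)+|c_t|^2(\chi^*f\chi)(\chi^*B\chi).$$
Since $|\chi|^2\le4\alpha$ and $\|B\|\le2$, this gives the third bound in (16). By (11) it also gives
$$\hat{\mathcal L}\langle fB\rangle=\langle fh\rangle\langle Bh\rangle-2\alpha\operatorname{Re}\langle Bfh\rangle+\mathcal O(\varepsilon\|f\|).$$
As $rar^*B=1$, one has $\langle Bh\rangle=\langle a(\ell+B)\rangle$ and $\langle Bfh\rangle=\langle af(\ell+B)\rangle$. This proves (15). ∎

**Lemma 5.** *One has $\nu(X^4)\le C$ and $\sum_{D\in\mathcal D}\nu(X_D^2)\le CW^{-c}$. Moreover, $\nu(X_{D_*}^2)\le CW^{-c}$ for $D_*=\{q:a_q>\varepsilon^{-1/4}\}$.*

*Proof.* Let $D$ be any set of open channels, $f_\tau=a1_De^{-2\alpha a\tau}$ and $p\in\{2,4\}$. Then $X_{f_\tau}\le X_D$ and $\partial_\tau X_{f_\tau}=-2\alpha X_{af_\tau}$. By (14) and (16),
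$$\hat{\mathcal L}X_{f_\tau}^p\le\partial_\tau X^p_{f_\tau}+C\big(\langle f_\tau h\rangle+\varepsilon\|f_\tau\|\big)X_D^{p-1}X .$$
Since $\|f_\tau\|\le\min\{\|a\|,C\tau^{-1}e^{-\alpha\tau/2}\}$, one has $\int_0^\infty\|f_\tau\|d\tau\le C\log W$. For $0<T\le\infty$, (6) gives
$$\int_0^T\langle f_\tau h\rangle\,d\tau=\frac{\langle1_D(1-e^{-2\alpha aT})h\rangle}{2\alpha}\le C\min\{\langle1_D\rangle,T\}^{1/3}.$$
Proposition 1, applied to $\int_0^TX_{f_\tau}^pd\tau$, now yields
$$\nu(X_D^p)\le\nu(X_{f_T}^p)+C\big(\min\{\langle1_D\rangle,T\}^{1/3}+\varepsilon\log W\big)\,\nu(X_D^{p-1}X)+CL^{-2}.$$

First let $D$ consist of all open channels, let $p=4$, and let $T$ be a small constant. Then $X_{f_T}\le1/(2\alpha T)$, and the middle term is at most $\frac12\nu(X^4)$. This gives the first claim.

For the other two claims take $p=2$ and $T=\infty$. For $D\in\mathcal D$ use $\langle1_D\rangle\le2/W$ and $\sum_{D\in\mathcal D}X_D\le(2M+1)X$. For $D_*$ use $\langle1_{D_*}\rangle\le M\varepsilon^{3/8}$. ∎

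**Lemma 6.** *Let $Z_f=G_f-Y_f1$. Then $\nu\big((\operatorname{tr}|Z_a|)^2\big)\le CW^{-c}$.*

*Proof.* Put
$$f_\tau=(a-\tfrac12)(1-1_{D_*})e^{-2\alpha a\tau},\qquad\Theta(t)=\sqrt{t^2+\varepsilon^2}-\varepsilon,\qquad F_\tau=\operatorname{tr}\Theta(Z_{f_\tau}).$$
One has $|\Theta'|\le1$ and $0\le\Theta''\le1/\varepsilon$. In an eigenbasis of $Z$, the second derivative of $\operatorname{Tr}\Theta(Z)$ in a Hermitian direction $B$ is the sum of the $|B_{ij}|^2$, weighted by divided differences of $\Theta'$. It is thus at most $\varepsilon^{-1}\operatorname{Tr}B^2$. Lemma 4 therefore gives
$$\hat{\mathcal L}F_\tau\le\partial_\tau F_\tau+\langle f_\tau h\rangle\operatorname{tr}|Z_a|+C\varepsilon\big(\|f_\tau\|+\|f_\tau\|^2\big)X .$$

Integrate over $\tau\in[0,\infty)$. As $\|f_\tau\|\le\varepsilon^{-1/4}e^{-\alpha\tau}$, the last term contributes at most $C\varepsilon^{1/2}X$. Since $\langle h\rangle=2\alpha$ and $h\ge a$,
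$$\int_0^\infty\langle f_\tau h\rangle\,d\tau\le\frac{\langle(1-\ell/2)h\rangle}{2\alpha}\le1-\frac{N}{4\alpha L}.$$
Because $Z_1=0$, one has $Z_a=Z_{f_0}+Z_{(a-1/2)1_{D_*}}$. Hence
$$F_0\ge\operatorname{tr}|Z_a|-\varepsilon-X_{D_*}-C\langle a1_{D_*}\rangle .$$
Apply Proposition 1 to $\int_0^\infty F_\tau d\tau$. With Lemma 5 and (6), this shows that $\frac N{4\alpha L}\,\nu(\operatorname{tr}|Z_a|)\le CW^{-c}$. Finally, $\operatorname{tr}|Z_a|\le X+C$ has a bounded fourth moment, so the claim follows by interpolation. ∎

*Proof of Proposition 2.* By (17), the coefficient of $t^2$ in $\log\det(v(t)^*v(t))$ is
$$-|y|^2|y'|^2+\operatorname{Re}\big((y^*y')^2\big)-2\operatorname{Re}(\omega\,y^*y').$$
The last two terms have mean zero by the phase rule. Proposition 1 with $F=\log\det(v^*v)$ thus gives
$$2\lambda^{-2}\Gamma_k=L\,\nu\big(\mathbb E|y|^2|y'|^2\big)+\mathcal O(L^{-2}).$$
Insert Lemma 3. Its error term is controlled by Lemma 5. Furthermore, $|X-Y_a|\le\operatorname{tr}|Z_a|$ and
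$$k^{-1}\big|\operatorname{tr}G_a^2-Y_a^2\big|\le C\operatorname{tr}|Z_a|+(\operatorname{tr}|Z_a|)^2 .$$
If $\beta=1$, then $Y_a=Y_a'$ by (8). So Lemma 6 and its primed version yield, for both values of $\beta$,
$$2\lambda^{-2}\Gamma_k=\frac{k(k+2-\beta)}L\,\big(\nu(Y_aY_a')+\mathcal O(W^{-c})\big).\tag{19}$$

It remains to compute one number. Take $f=\ell$ in (15). Here $Y_{a\ell}=1$ and $\langle\ell h\rangle=2\langle\ell\rangle Y_a'$. Proposition 1 with $F=Y_\ell$ therefore gives
$$\nu(Y_aY_a')=\frac{\alpha}{\langle\ell\rangle}+\mathcal O(\varepsilon).\tag{20}$$
Together with (19), this completes the proof. ∎

## 4. Extension to macroscopic $k$

Choose $s$ such that $\langle m_s\rangle=k/L$. As $m_s\ge1-a/s$ and $k\le(1-\frac1{2M})N$, one has $s\le C$. Put
$$\sigma=\Big\langle\frac{a^2}{\sqrt{a^2+s^2}}\Big\rangle .$$
Then $g(\langle m_s\rangle)=s\sigma$ and $\partial_s\sigma=-s\,\partial_s\langle m_s\rangle$. It follows that
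$$\int_0^{k/L}g=\tfrac12(\alpha^2-\sigma^2).\tag{21}$$

**Proposition 3.** *For $k\le(1-\frac1{2M})N$,*
$$\Gamma_k=\lambda^2L\Big(\int_0^{k/L}g+\mathcal O(W^{-1/42})\Big).$$

The proof measures volumes in a diagonal metric that is adapted to the current state $z$. Two different choices of this metric give matching bounds.

Label the plane wave basis of $\mathbb C^{2N}$ by $i=(q,\pm)$. Let $\mathcal G=\operatorname{diag}(1,-1)$, and write $[f]=L^{-1}\sum_if_i$. Let $w$ be an isometry onto the orthogonal complement of the range of $v$ in $\mathbb C^N$. For $u\in\mathbb R^{2N}$, regarded as a diagonal matrix, put
$$\Psi(z,u)=\log\det(v^*v)+\log\det(\Phi^*e^u\Phi),\qquad\Phi=\binom{w}{r^*w}.$$
This function is $\mathbb T$-invariant and has degree one.

Let $Q$ be the orthogonal projection on the range of $e^{u/2}\Phi$, and let $n_i=Q_{ii}\in[0,1]$. Then
$$\sum_in_i=N-k,\qquad\partial_{u_i}\Psi=n_i,\qquad\partial_{u_i}\partial_{u_j}\Psi=n_i\mathbf 1_{i=j}-|Q_{ij}|^2 .$$
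The Hessian is the Laplacian of a weighted graph with degrees $n_i(1-n_i)$. Consequently
$$0\le\nabla_u^2\Psi\le2\operatorname{diag}\big(n_i(1-n_i)\big).\tag{22}$$

With $\kappa=W^{-1/14}$ and $n^*_{(q,\pm)}=\frac12(1-(m_s)_q)$, define
$$F^-(z)=\min_u\Big(\Psi(z,u)-\sum_i\big(n_i^*u_i-\kappa\cosh u_i\big)\Big),$$
$$F^+(z)=\max_u\Big(\Psi(z,u)-\sum_i\big(\tfrac12\log(1+e^{2u_i})+\kappa\cosh u_i\big)\Big).$$
Both extrema are attained. With $\bar n_i=e^{2u_i}/(1+e^{2u_i})$, the critical points are characterized by
$$n=n^*-\kappa\sinh u\quad\text{for }F^-,\qquad\qquad n=\bar n+\kappa\sinh u\quad\text{for }F^+.\tag{23}$$

**Lemma 7.** *In both cases the critical point $u$ is unique, and $F^\pm$ is a test function of degree one. With*
$$\mathcal A=[ae^u(1-n)],\qquad\mathcal B=[ae^{-u}n],\qquad\mathcal J=[a\mathcal Gn]$$
*evaluated at the critical point,*
$$L^{-1}\hat{\mathcal L}F^\pm=\mathcal A\mathcal B+\mathcal J^2-\alpha^2+\mathcal O(W^{-1/42}).$$

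*Proof.* By (23), every critical point satisfies $e^{|u_i|}\le3/\kappa$. For $F^-$ the Hessian in $u$ is at least $\kappa$ everywhere, so the critical point is unique.

For $F^+$, (23) implies $|n_i-\frac12|\ge|\bar n_i-\frac12|$. By (22), the Hessian at any critical point is therefore at most
$$\operatorname{diag}\big(2n(1-n)-2\bar n(1-\bar n)-\kappa\big)\le-\kappa .$$
So all critical points are nondegenerate maxima. The function tends to $-\infty$ at infinity. Hence the basins of these maxima under the gradient flow are disjoint open sets that cover $\mathbb R^{2N}$, and there is only one.

In both cases the inverse Hessian has norm at most $1/\kappa$. The implicit function theorem gives smoothness and polynomial bounds on the derivatives of $F^\pm$.

We first differentiate at fixed $u$. Since $v(t)=(1+\imath t\chi\xi^*)^{-1}v$, the orthogonal complement of its range is spanned by $w(t)=(1-\imath t\xi\chi^*)w$. From (10) one obtains
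$$\Phi(t):=\binom{w(t)}{r(t)^*w(t)}=(1-\imath t\,\mathcal G\Xi\Xi^*)\Phi .$$
By (9),
$$\Psi(z(t),u)=\log\det\big(\Phi(t)^*e^u\Phi(t)\big)-\log|1+\imath t\omega|^2 .$$
Put $\mathsf p=e^{u/2}\mathcal G\Xi$ and $\mathsf q=e^{-u/2}\Xi$, so that $e^{u/2}\Phi(t)=(1-\imath t\,\mathsf p\mathsf q^*)e^{u/2}\Phi$. In an orthonormal basis of the range of $Q$ whose first vector is parallel to $Q\mathsf q$, only the first vector moves. Thus the determinant is multiplied by
$$|1-\imath t\,\mathsf q^*Q\mathsf p|^2+t^2|Q^\perp\mathsf p|^2|Q\mathsf q|^2 .$$
The coefficient of $t^2$ in $\Psi(z(t),u)$ is therefore
$$|Q^\perp\mathsf p|^2|Q\mathsf q|^2+\operatorname{Re}\big((\mathsf q^*Q\mathsf p)^2\big)-\operatorname{Re}(\omega^2).$$
The three quadratic forms $|Q^\perp\mathsf p|^2$, $|Q\mathsf q|^2$ and $\mathsf q^*Q\mathsf p$ in $\Xi$ have means $\mathcal A$, $\mathcal B$ and $\mathcal J$. Their matrices have norm at most $3/\kappa$. Also $\mathbb E\,\omega^2=\alpha^2$ by the phase rule. By (11), the mean of the coefficient is
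$$\mathcal A\mathcal B+\mathcal J^2-\alpha^2+\mathcal O(W^{-1/6}\kappa^{-2}),$$
and $W^{-1/6}\kappa^{-2}=W^{-1/42}$.

The motion of the critical point changes the second derivative by at most $\kappa^{-1}\sum_i\dot n_i^2$, where $\dot n$ is taken at fixed $u$. As $\dot Q=-\imath Q^\perp\mathsf p\mathsf q^*Q+\imath Q\mathsf q\mathsf p^*Q^\perp$, (12) gives
$$\mathbb E\sum_i\dot n_i^2\le4\max_i\|(Q^\perp\mathsf p)_i\|_{L^4}^2\sum_i\|(Q\mathsf q)_i\|_{L^4}^2\le\frac{C\|a\|}{\kappa^2L}.$$
The resulting error is $\mathcal O(W^{-1/3}\kappa^{-3})$, which is smaller than the previous one. ∎

*Proof of Proposition 3.* By Proposition 1, Lemma 7 and (21), it suffices to prove two bounds, for every $z$:
$$\mathcal A\mathcal B\ge\sigma^2-C\kappa^{1/3}\quad\text{for }F^-,\qquad\qquad\mathcal A\mathcal B+\mathcal J^2\le\sigma^2+C\kappa^{2/3}\quad\text{for }F^+ .$$

Consider $F^-$. Since $s\le C$, one has $c\le n_i^*\le\frac12$. Since $\sum_in_i^*=N-k$, (23) gives $[e^u]=[e^{-u}]=:\Sigma$. It also gives $1-n_i\ge\frac12$ where $u_i>0$, and $n_i\ge c$ where $u_i<0$. Hence both $\mathcal A$ and $\mathcal B$ are at least $c(\Sigma-2)$.

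If this number exceeds $\alpha\ge\sigma$, there is nothing to prove. Otherwise $\Sigma\le C$, and so $[|n-n^*|]\le C\kappa$. The Cauchy–Schwarz inequality and (6) then give
$$\sqrt{\mathcal A\mathcal B}\ge\big[a\sqrt{n(1-n)}\big]\ge\big[a\sqrt{n^*(1-n^*)}\big]-C\,[a|n-n^*|]\ge\sigma-C\kappa^{1/3}.$$

Consider $F^+$. From (23) and $0\le n_i\le1$ one gets
$$|n_i-\bar n_i|\le\min\{\kappa e^{|u_i|},e^{-2|u_i|}\}\le\kappa^{2/3}.$$
Moreover $(n_i-\bar n_i)\sinh u_i\ge0$. Therefore
$$\sqrt{\mathcal A\mathcal B}\le\tfrac12(\mathcal A+\mathcal B)=\tfrac12\big[a(e^u-2n\sinh u)\big]\le\big[a\sqrt{\bar n(1-\bar n)}\big].$$
Introduce the complex numbers $\rho_i=2\sqrt{\bar n_i(1-\bar n_i)}+\imath\,\mathcal G_i(1-2\bar n_i)$, which have modulus one. The last two displays imply
$$\mathcal A\mathcal B+\mathcal J^2\le\big|\tfrac12[a\rho]\big|^2+C\kappa^{2/3},\qquad\tfrac12\big[\operatorname{Re}(-\imath\mathcal G\rho)\big]=\frac kL+\mathcal O(\kappa^{2/3}).$$
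Choose $t\in\mathbb R$ such that $e^{\imath t}[a\rho]\ge0$. Then
$$\big|\tfrac12[a\rho]\big|+\frac{sk}L-C\kappa^{2/3}\le\tfrac12\big[\operatorname{Re}\big((e^{\imath t}a-\imath s\mathcal G)\rho\big)\big]\le\tfrac12\big\langle|e^{\imath t}a-\imath s|+|e^{\imath t}a+\imath s|\big\rangle .$$
By the parallelogram law, the right-hand side is at most $\langle\sqrt{a^2+s^2}\rangle=\sigma+sk/L$. Hence $|\frac12[a\rho]|\le\sigma+C\kappa^{2/3}$, as required. ∎

*Proof of Theorem 1.* Let $0\le\varrho\le(1-\frac1{2M})N/L$. The corresponding parameter $s$ is bounded and comparable to $\varrho$. Since $a\ge\frac12$, (5) gives
$$c\le g'(\varrho)\le C,\qquad g(\varrho)=g'(0)\,\varrho\,(1+\mathcal O(\varrho^2)).$$
Put $g_j=g((j-1+1/\beta)/L)$. Use Proposition 2 for $k\le LW^{-1/100}$. For larger $k$ use Proposition 3, noting that then $(k/L)^2\ge W^{-1/50}$ and that $\frac1{50}<\frac1{42}$. For some absolute $c_1>0$ and all $k\le(1-\frac1{2M})N$, one obtains
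$$\lambda^{-2}\Gamma_k=\sum_{j\le k}g_j+\mathcal O(W^{-2c_1}k^2/L).$$

Now let $J=\lceil jW^{-c_1}\rceil$. Since the exponents are ordered,
$$\frac{\Gamma_j-\Gamma_{j-J}}J\le\gamma_j\le\frac{\Gamma_{j+J-1}-\Gamma_{j-1}}J .$$
After division by $\lambda^2$, both bounds differ from $g_j$ by at most
$$C\Big(\frac{J-1}L+\frac{W^{-2c_1}j^2}{JL}\Big)\le CW^{-c_1}\frac jL\le CW^{-c_1}g_j .$$
This proves (3). Formula (4) is the case $j=1$. ∎

## 5. An application to wide strips

*Proof of Corollary 1.* For $d=2$ the multiplicities are at most two, and $N\ge cW$ for $E\in I$ and large $W$.

One has $\langle a^{3/2}\rangle=W^{-1}\sum_qf(E-\epsilon_q)$, where $f(t)=(4-t^2)^{-3/4}\mathbf 1_{|t|<2}$. Since $\|f(\cdot+t)-f\|_{L^1}\le C|t|^{1/4}$,
$$\int dE\,\big|\langle a^{3/2}\rangle-\langle a^{3/2}\rangle_E\big|\le CW^{-1/4}.$$
The function $\langle a^{3/2}\rangle_E$ is bounded on $I$, because there $E+2\cos\theta$ crosses the levels $\pm2$ only transversally. Hence (2) holds with a fixed $M$ outside a set of measure $\mathcal O(W^{-1/4})$. Enlarge $M$ so that $|V_n(x)|\le M$ and $\varrho_0\le1-1/M$.

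Next,
$$\epsilon_q-\epsilon_{q'}=4\sin\frac{\pi(q+q')+\varphi}W\,\sin\frac{\pi(q-q')}W .$$
So distinct eigenvalues are at distance at least $c(\varphi)W^{-2}$. By Lemma 8 below, $\delta\ge W^{-576}$ outside a set of measure $\mathcal O(1/W)$. Let $\mathcal E_W$ be the union of the two exceptional sets, and let $K'=577K$. Then Theorem 1 applies.

Finally, consider any sequence $E_W\in I\setminus\mathcal E_W$ that converges to some $E$. The distributions of $a$ under $\langle\cdot\rangle$ and under $\langle\cdot\rangle_{E_W}$ both converge weakly to its distribution under $\langle\cdot\rangle_E$. Their moments of order $3/2$ are bounded, while the integrands in (1) and (5) grow at most linearly in $a$. Therefore $g'/g'_{E_W}\to1$ uniformly on $[0,\varrho_0N/W]$, and hence $g/g_{E_W}\to1$ as well. Compactness of $I$ gives the stated uniformity. ∎

## Appendix: Small divisors

**Lemma 8.** *Let $\Delta\le1$ be a lower bound for the distance between distinct eigenvalues of $A$. For $0<t<1$, the set $\{E:\delta\le t\}$ has measure at most $C_dL^4\Delta^{-1/2}t^{1/96}$.*

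*Proof.* The conditions $|(\epsilon_q-E)^2-4|\le t^2$ remove a set of measure at most $CLt^2$.

Fix $p\le4$ distinct eigenvalues $\epsilon_1<\dots<\epsilon_p$ and nonzero integers $l_\mu$ with $\sum|l_\mu|\le4$. There are at most $(2L+1)^4$ such choices. On the interval where these channels are open, put $f(E)=\sum_\mu l_\mu\vartheta_\mu(E)$. Then $f'=\sum_\mu l_\mu/y_\mu$, where $y_\mu^2=4-(\epsilon_\mu-E)^2$. The product over all choices of signs
$$\mathcal P=\prod_{\tau\in\{\pm1\}^p}\ \sum_\mu\tau_\mu l_\mu\prod_{\mu'\ne\mu}y_{\mu'}$$
is even in each $y_\mu$. Hence it is a real polynomial in $E$, of degree at most $48$. On the interval considered, $|\mathcal P|\le C|f'|$.

At $E=\epsilon_p+2$ one has $y_p=0$ and $|y_\mu|^2\ge4\Delta$ for $\mu<p$. So $|\mathcal P|\ge\Delta^{24}$ at that point. The Remez inequality [13] states that a polynomial of degree at most $n$ satisfies $\sup_J|\mathcal P|\le(4|J|/|S|)^n\sup_S|\mathcal P|$ for every measurable subset $S$ of an interval $J$. With $J=[-2d,2d]$, it shows that $|\mathcal P|\le\sqrt t$ only on a subset of $J$ of measure at most $C\Delta^{-1/2}t^{1/96}$.

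The remaining energies form a bounded number of intervals on which $|f'|\ge c\sqrt t$. Since $|f|\le4\pi$, the inequality $|e^{\imath f}-1|\le t$ holds there on a set of measure at most $C\sqrt t$. Summing over all choices completes the proof. ∎
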